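\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.4cm]{geometry}
\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\Oo}{\mathcal{O}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\norm}[1]{\Vert#1\Vert}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemm}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{coro}{Corollary}[section]
\numberwithin{equation}{section}
\title{\bf Logarithmic decay and its failure for a hyperbolic-parabolic coupled system in Lipschitz domains}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We study a wave equation and a heat equation coupled through the natural transmission conditions. In smooth domains, classical solutions are known to decay like $1/\log t$ without geometric restriction. We determine what remains of this in Lipschitz domains. The decay is always at least $(\log t)^{-1/\kappa}$ for some $\kappa\ge1$. In the plane one can take $\kappa=1$. In every dimension $n\ge3$ this is false, and no exponent $\kappa$ works for all Lipschitz domains. The same construction gives a bounded Lipschitz domain on which the Lebeau--Robbiano spectral inequality fails and the heat equation is not null controllable.
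\end{abstract}

\section{Introduction and results}

We consider the linearized fluid-structure model of Zhang and Zuazua \cite{ZZ}, and ask how much regularity of the boundary is needed for the logarithmic decay of its energy.

Let $\Omega\subset\R^n$, $n\ge2$, be a bounded connected Lipschitz open set, that is, one lying locally above a Lipschitz graph. Let $\Omega_1\subset\Omega$ be a nonempty Lipschitz open set, and put $\Omega_2=\Omega\setminus\overline\Omega_1$, $\gamma=\Omega\cap\partial\Omega_1$ and $\Gamma_j=\partial\Omega_j\cap\partial\Omega$. The interface $\gamma$ may reach $\partial\Omega$. With $\partial_n$ the derivative along a fixed normal to $\gamma$, the system is
\begin{equation}\label{sys}
\left\{\begin{array}{ll}
\partial_tu-\Delta u=0&\text{in }(0,\infty)\times\Omega_1,\\
\partial_t^2v-\Delta v=0&\text{in }(0,\infty)\times\Omega_2,\\
u=0\text{ on }(0,\infty)\times\Gamma_1,\quad v=0&\text{on }(0,\infty)\times\Gamma_2,\\
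u=\partial_tv,\quad\partial_nu=\partial_nv&\text{on }(0,\infty)\times\gamma.
\end{array}\right.
\end{equation}

Under geometric control assumptions the decay is polynomial \cite{ZZ,D,ALT}. Without them, Fathallah \cite{F} proved the rate $1/\log t$ when the boundaries are smooth and $\gamma\Subset\Omega$. Muha, Schwarzacher and Webster \cite{MSW} showed that this rate cannot be improved in an ellipse. For Kelvin--Voigt damping in $C^2$ domains, Burq \cite{B} obtained the same rate by reduction to an estimate for the Helmholtz equation. We use his reduction, which needs no Carleman estimate at the interface.

The difficulty therefore lies at $\partial\Omega$. Apraiz, Escauriaza, Wang and Zhang \cite{AEWZ} proved the spectral inequality of Lebeau and Robbiano \cite{LR} in Lipschitz domains that are \emph{locally star-shaped}. This means that each boundary point lies in an open ball whose intersection with $\Omega$ is star-shaped about the center. The class contains the $C^1$ domains, the convex domains, the Lipschitz polyhedra and the domains with Lipschitz constant less than $1/2$. To our knowledge the general Lipschitz case was open; the spectral inequality is still a hypothesis in \cite{CLL}.

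We now give the functional setting. Put $z=u$ in $\Omega_1$, $z=\partial_tv$ in $\Omega_2$, and $p=\nabla v$. Let
$$H=L^2(\Omega)\times\mathcal G,\qquad \mathcal G=\{\nabla\zeta|_{\Omega_2}:\zeta\in H^1_0(\Omega)\}\subset L^2(\Omega_2)^n.$$
The space $\mathcal G$ is closed (see Section 2). Define
$$\A(z,p)=\big(\dv(1_{\Omega_1}\nabla z+1_{\Omega_2}p),\ \nabla z|_{\Omega_2}\big)$$
on the pairs with $z\in H^1_0(\Omega)$ for which the divergence is in $L^2(\Omega)$. Then (\ref{sys}) reads $\partial_tU=\A U$, the energy is $E(t)=\frac12\norm{U(t)}_H^2$, and
\begin{equation}\label{diss}
\re(\A U,U)=-\norm{\nabla z}^2_{L^2(\Omega_1)}.
\end{equation}
By the Lax--Milgram lemma $1-\A$ is onto, so $\A$ generates a contraction semigroup.

Our main results are the following.

\begin{theo}\label{TR}
The imaginary axis lies in the resolvent set of $\A$, and there are $C>0$ and $\kappa\ge1$ such that
$$\norm{(\A-i\mu)^{-1}}_{\mathcal L(H)}\le Ce^{C|\mu|^\kappa},\qquad\mu\in\R.$$
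One can take $\kappa=1$ if $n=2$, and in any dimension if $\Omega$ is locally star-shaped.
\end{theo}

\begin{theo}\label{DE}
With the same $\kappa$, the solutions with $U(0)\in D(\A)$ satisfy
$$\sqrt{E(t)}\le C\,(\log(t+2))^{-1/\kappa}\norm{U(0)}_{D(\A)}.$$
\end{theo}

\begin{theo}\label{CE}
Let $n\ge3$ and $\kappa\ge1$. There is a bounded Lipschitz domain $\Omega\subset\R^n$ with the following property. For every ball $\Omega_1\Subset\Omega$ we have $\norm{(\A-i\mu)^{-1}}\ge e^{\mu^\kappa}$ along a sequence $\mu\to\infty$, and
$$\limsup_{t\to\infty}\ (\log t)^{1/\kappa}\norm{e^{t\A}\A^{-1}}_{\mathcal L(H)}=\infty.$$
\end{theo}

Thus the theorem of \cite{F} extends to all Lipschitz domains if and only if $n=2$. For $n\ge3$, Theorem \ref{DE} is the best statement of its form for this class. The locally star-shaped case only combines the ideas of \cite{B} and \cite{AEWZ}; the main new points are the planar case and Theorem \ref{CE}. We do not determine the best $\kappa$ for a given Lipschitz constant.

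\begin{coro}\label{heat}
For $n\ge3$ there is a bounded Lipschitz domain $\Omega\subset\R^n$ on which the Dirichlet heat equation is not null controllable, in any time, by $L^2$ controls supported in any open set $\omega\Subset\Omega$. In particular the Lebeau--Robbiano spectral inequality fails on $\Omega$.
\end{coro}

The strategy for Theorem \ref{CE} is as follows. We attach to a cylinder a thin circular notch, and trap a whispering gallery mode at its bottom. The walls of the notch carry slanted grooves. A grooved wall supports a wave that vanishes on it and decays away from it. A chain of such waves, placed alternately on the two walls, decays faster and faster along the notch. The errors are removed by a Carleman estimate and a very small displacement of the boundary. Chaining waves of increasing frequency goes back to Pli\'s \cite{P} and Meshkov \cite{M}, who perturb the coefficients of the equation. Products of sines vanishing on a staircase are classical in the theory of echelette gratings.

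The paper is organized as follows. Section 2 deduces all the results from two statements on the Helmholtz equation, Theorems \ref{obs} and \ref{quasi}. Section 3 gives a Carleman estimate in rough domains and proves Theorem \ref{obs}. Section 4 proves Theorem \ref{quasi}. Appendices A and B construct the two kinds of waves used there.

\section{Proof of the main results}

Write $P=\Delta+\mu^2$ and $D(G)=\{\phi\in H^1_0(G):\Delta\phi\in L^2(G)\}$. The $L^2$ norm is denoted by $\norm\cdot$, and $\norm\cdot_B$ is the $L^2$ norm on the part of the domain that lies in $B$.

\begin{theo}\label{obs}
Let $\omega\Subset\Omega$ be a ball. There are $C>0$ and $\kappa\ge1$ such that
$$\norm\phi\le Ce^{C\mu^\kappa}\big(\norm{P\phi}+\norm\phi_\omega\big),\qquad\phi\in D(\Omega),\ \mu\ge0.$$
One can take $\kappa=1$ if $n=2$ or if $\Omega$ is locally star-shaped.
\end{theo}

\begin{theo}\label{quasi}
Let $n\ge3$ and $\kappa\ge1$. There are a bounded Lipschitz domain $\Omega\subset\R^n$, numbers $\mu_k\to\infty$ and functions $\phi_k\in D(\Omega)$ such that
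$$\norm{\phi_k}=1,\qquad\norm{(\Delta+\mu_k^2)\phi_k}\le e^{-\mu_k^\kappa},$$
and such that $\phi_k$ vanishes on any given compact subset of $\Omega$ for $k$ large.
\end{theo}

\noindent{\bf Proof of Theorem \ref{TR}.}
We first show that each $p\in\mathcal G$ is of the form $\nabla\zeta|_{\Omega_2}$ with $\norm\zeta_{H^1_0(\Omega)}\le C\norm p$. This also proves that $\mathcal G$ is closed. Take any $\zeta$ representing $p$, extend it by zero, and restrict it to the Lipschitz set $\R^n\setminus\overline\Omega_1$. On the components contained in $\Omega$, subtract its mean. On each other component it vanishes on a fixed nonempty open set. By Poincar\'e's inequality the result has $H^1$ norm $O(\norm p)$. A bounded extension to $\R^n$ vanishes outside $\Omega$, and is the required function.

The resolvent set contains the right half-plane, and boundary points of the spectrum are approximate eigenvalues. So a priori bounds suffice. Let $(\A-i\mu)U=F$, with $U=(z,p)$ and $F=(f,g)$. By (\ref{diss}),
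\begin{equation}\label{small}
\norm F+\norm{\nabla z}_{\Omega_1}\le\Xi:=\norm F+\norm F^{1/2}\norm U^{1/2}.
\end{equation}

If $\mu=0$, then $\nabla z=g$ in $\Omega_2$, so $\norm z_{H^1}\le C\Xi$. Testing the first equation with the function $\zeta$ above gives $\norm p\le C\Xi$. Hence $\norm U\le C\norm F$, and $\A-i\mu$ is invertible for $|\mu|\le\mu_0$, for some $\mu_0>0$.

Let $|\mu|\ge\mu_0$. Eliminating $p=(\nabla z-g)/(i\mu)$, we obtain
$$Pz=i\mu f+\dv\big(1_{\Omega_2}g+(1-i\mu)1_{\Omega_1}\nabla z\big),\qquad\norm{Pz}_{H^{-1}(\Omega)}\le C|\mu|\,\Xi.$$
Fix a ball $\omega\Subset\Omega_1$ and a real $\chi\in C_0^\infty(\Omega_1)$ equal to $1$ on $\omega$. Multiply $\Delta z-i\mu z=f$ by $\chi^2\bar z$ and take imaginary parts. This gives $\norm z_\omega\le C\Xi$.

Let $z_1\in H^1_0(\Omega)$ solve $(\Delta-1)z_1=Pz$. Then $\norm{z_1}_{H^1}\le C|\mu|\Xi$, and $z-z_1\in D(\Omega)$ satisfies $P(z-z_1)=-(1+\mu^2)z_1$. Theorem \ref{obs} yields $\norm z\le Ce^{C|\mu|^\kappa}\Xi$. The same bound for $\nabla z$ follows from the equation, and then it holds for $p$. In view of (\ref{small}), Young's inequality completes the proof.\hfill$\square$

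\medskip\noindent{\bf Proof of Theorem \ref{DE}.}
We use the theorem of Batty and Duyckaerts \cite{BD}. If a bounded semigroup satisfies $\norm{(\A-i\mu)^{-1}}\le M(|\mu|)$ on $\R$, with $M$ continuous and increasing, then $\norm{e^{t\A}\A^{-1}}\le C/M_{\log}^{-1}(t/C)$ for large $t$, where $M_{\log}(s)=M(s)[\log(1+M(s))+\log(1+s)]$. Take $M(s)=Ce^{Cs^\kappa}$.\hfill$\square$

\medskip\noindent{\bf Proof of Theorem \ref{CE}.}
Apply Theorem \ref{quasi} with exponent $\kappa+1$. For large $k$, the function $\phi_k$ vanishes near $\overline\Omega_1$. Hence $(i\mu_k\phi_k,\nabla\phi_k)\in D(\A)$, and $\A-i\mu_k$ maps this pair to $((\Delta+\mu_k^2)\phi_k,0)$. After normalization we have unit vectors $U_k$ with $\norm{(\A-i\mu_k)U_k}\le e^{-\mu_k^{\kappa+1}}$. This gives the resolvent bound.

At the time $t_k=\frac12e^{\mu_k^{\kappa+1}}$, Duhamel's formula gives $\norm{e^{t_k\A}U_k}\ge\frac12$. Since $\norm{\A U_k}\le2\mu_k$, we get $\norm{e^{t_k\A}\A^{-1}}\ge1/(4\mu_k)$, and the last assertion follows.\hfill$\square$

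\medskip\noindent{\bf Proof of Corollary \ref{heat}.}
Apply Theorem \ref{quasi} with $\kappa=3$. Duhamel's formula gives $\norm{e^{t\Delta}\phi_k-e^{-t\mu_k^2}\phi_k}\le te^{-\mu_k^3}$. So, for fixed $T$ and large $k$,
$$\norm{e^{T\Delta}\phi_k}\ge\tfrac12e^{-T\mu_k^2},\qquad\sup_{t\le T}\norm{e^{t\Delta}\phi_k}_\omega\le Te^{-\mu_k^3}.$$
The observability inequality dual to null controllability is therefore false. It would follow from the spectral inequality \cite[Theorem 1]{AEWZ}, so the latter is false too.\hfill$\square$

\section{Carleman estimate and consequences}

In this section $G$ is any bounded open set. Since $P$ is real, we may assume that all functions are real. We shall often use Caccioppoli's inequality: for $\phi\in D(G)$ and $\chi$ Lipschitz,
\begin{equation}\label{cacc}
\norm{\chi\nabla\phi}\le C\big(\norm{\phi\nabla\chi}+(1+\mu)\norm{\chi\phi}+\norm{\chi P\phi}\big).
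\end{equation}

\subsection{Statement and proof of the estimate}

A smooth function $\varphi$ on an open set $\mathcal U$ is called \emph{admissible} if every forward integral curve of $\nabla\varphi$ in $\mathcal U$ that starts in $G$ stays in $G$. This holds if $G\cap\mathcal U=\{\g>0\}$, with $\g$ Lipschitz and $\nabla\varphi\cdot\nabla\g\ge0$ almost everywhere.

\begin{lemm}\label{carl}
Let $\varphi$ be admissible and let $\phi\in D(G)$ have compact support in $\mathcal U$. Put $w=e^\varphi\phi$, $\mathcal S=\Delta+|\nabla\varphi|^2+\mu^2$ and $\mathcal T=2\nabla\varphi\cdot\nabla+\Delta\varphi$. Then
$$\norm{e^\varphi P\phi}^2\ge\norm{\mathcal Sw}^2+\norm{\mathcal Tw}^2+4\int\big[\varphi''(\nabla w,\nabla w)+\varphi''(\nabla\varphi,\nabla\varphi)w^2\big]-\int(\Delta^2\varphi)w^2.$$
\end{lemm}

\begin{proof}
Let $\Phi_t$ be the flow of $\nabla\varphi$. For small $t>0$, the function $w_t=w\circ\Phi_{-t}$ belongs to $H^1_0(G)$, and
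$$\int|\nabla w_t|^2-\int|\nabla w|^2\ge2\int\nabla w\cdot\nabla(w_t-w)=-2\int\Delta w\,(w_t-w).$$
Change variables in the first integral, divide by $t$ and let $t\to0$. We obtain a one-sided form of Rellich's identity,
$$-2\int\Delta w\,\nabla\varphi\cdot\nabla w\ge\int\big[2\varphi''(\nabla w,\nabla w)-\Delta\varphi|\nabla w|^2\big].$$
The other terms of $(\mathcal Sw,\mathcal Tw)$ can be integrated by parts in $H^1_0(G)$. This gives
$$-(\mathcal Sw,\mathcal Tw)\ge2\int\big[\varphi''(\nabla w,\nabla w)+\varphi''(\nabla\varphi,\nabla\varphi)w^2\big]-\frac12\int(\Delta^2\varphi)w^2.$$
It remains to note that $e^\varphi P\phi=\mathcal Sw-\mathcal Tw$.
\end{proof}

We say that a set $B'$ is \emph{controlled from $B$} within $\mathcal W$ if, for some $C$,
\begin{equation}\label{ctrl}
\norm\phi_{B'}\le e^{-\lambda}\norm\phi_{\mathcal W}+e^{C\lambda}\big(\norm{P\phi}_{\mathcal W}+\norm\phi_B\big)
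\end{equation}
for all $\phi\in D(G)$, $\mu\ge0$ and $\lambda\ge1+\mu$. This relation is stable under finite unions. It is also transitive: apply the second inequality with a large multiple of $\lambda$. A chain of $k$ such inequalities with a common constant has a constant at most $C^k$.

\begin{lemm}\label{prop}
Let $\psi$ be admissible and without critical points in $\mathcal U$. Let $\chi\in C_0^\infty(\mathcal U)$ and $a<a'$. Suppose that $B$ contains the $\varrho$-neighborhood of $\overline G\cap\supp\nabla\chi\cap\{\psi\ge a\}$. Then $\{\chi=1,\ \psi\ge a'\}$ is controlled from $B$ within $\mathcal U$. The constant depends only on $\psi,\chi,\mathcal U,a,a',\varrho$.
\end{lemm}

\begin{proof}
Take $\varphi=\lambda e^{\sigma\psi}$ and $w=e^\varphi\chi\phi$. On $\supp\chi$ we have
$$\varphi''\ge-C\sigma\varphi\,\mathrm{Id},\qquad\varphi''(\nabla\varphi,\nabla\varphi)\ge(c\sigma^4-C\sigma^3)\varphi^3.$$
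Moreover
$$\int\varphi|\nabla w|^2=-\int\varphi w\,\mathcal Sw+\int\Big[\varphi(|\nabla\varphi|^2+\mu^2)+\frac12\Delta\varphi\Big]w^2.$$
Fix $\sigma$ large. For $\lambda\ge C(1+\mu)$, Lemma \ref{carl} then gives $\norm{e^\varphi\chi\phi}\le\norm{e^\varphi P(\chi\phi)}$. We split $[\Delta,\chi]\phi$ according to whether $\psi\ge a$ or $\psi<a$, and estimate both parts by (\ref{cacc}). Dividing by $\exp(\lambda e^{\sigma a'})$ and replacing $\lambda$ by a large multiple gives (\ref{ctrl}).
\end{proof}

The choice $\psi=-|x-x_0|$ gives a form of the three-ball inequality; compare \cite[Lemma 3]{AEWZ}.

\begin{coro}\label{three}
Let $0<\varrho_1<\varrho_2<\varrho_3$, and let $G\cap B(x_0,\varrho_3)$ be star-shaped about $x_0$. Then $B(x_0,\varrho_2)$ is controlled from $B(x_0,\varrho_1)$ within $B(x_0,\varrho_3)$. The constant depends only on $n$ and the radii.
\end{coro}

\subsection{Proof of Theorem \ref{obs}}

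Here $G=\Omega$ and $\mathcal W=\R^n$.

\medskip\noindent{\it General Lipschitz domains.}
By Hardy's inequality and (\ref{cacc}), the norm of $\phi$ within distance $c/(1+\mu)$ of $\partial\Omega$ is at most $\frac14(\norm\phi+\norm{P\phi})$, if $c$ is small. The rest of $\Omega$ is covered by $O((1+\mu)^n)$ balls. Each of them is joined to $\omega$ by a Harnack chain of $O(\log(2+\mu))$ interior balls. By scaling, Corollary \ref{three} applies to every link with a common constant. So (\ref{ctrl}) holds for each ball of the covering, with $B=\omega$ and with $(2+\mu)^C$ in place of $C$. Take for $\lambda$ a large multiple of $1+\mu$ and sum. This proves the estimate for some $\kappa$.

\medskip
Let $F$ be the set of points of $\overline\Omega$ having no neighborhood controlled from $\omega$. It is closed, and $F\subset\partial\Omega$ by Corollary \ref{three}. If $F$ is empty, then compactness and (\ref{ctrl}) with $\lambda=1+\mu$ give the estimate with $\kappa=1$. When $\Omega$ is locally star-shaped, $F$ is empty by Corollary \ref{three}.

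\medskip\noindent{\it Planar domains.}
We start with an observation.
\begin{itemize}
\item[$(*)$] Suppose that near $x\in F$ we have $\Omega=\{x_2>g(x_1)\}$, with $g$ Lipschitz, and that $\psi$ is smooth with $\nabla\psi\cdot(-g',1)\ge c>0$ almost everywhere. Then $\psi|_F$ has no local maximum at $x$.
\end{itemize}
Otherwise, subtract $|\cdot-x|^2$ from $\psi$ to make the maximum strict. Take $\chi$ with small support and equal to $1$ near $x$. Choose $a<a'<\psi(x)$ such that $\psi<a$ on $F\cap\supp\nabla\chi$. The compact set $\overline\Omega\cap\supp\nabla\chi\cap\{\psi\ge a\}$ misses $F$, so it has a neighborhood controlled from $\omega$. By Lemma \ref{prop} the same is true of $x$, a contradiction.

Next we show that $F$ contains no arc. Suppose that it contains an open arc, which we may take inside one coordinate patch. For an open subarc $\sigma$, let $o(\sigma)<\pi$ be the essential oscillation of the angle of the tangent. Rotate the axes so that the essential infimum and supremum of this angle on $\sigma$ are $\mp o(\sigma)/2$. Then $\sigma$ is a Lipschitz graph $x_2=g(x_1)$, with $\Omega$ above it. There are two cases.
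\begin{enumerate}
\item Some subarc has $o(\sigma)<0.4$. Then $|g'|\le\frac14$, say for $|x_1|\le l$. The function $\psi=x_2-x_1^2/l$ has an interior maximum on this piece, and $\nabla\psi\cdot(-g',1)\ge\frac12$. This contradicts $(*)$.
\item We have $\inf o\ge0.4$. Choose $\sigma$ with $o(\sigma)<\inf o+0.1$. On every subarc of $\sigma$ the angle then takes both signs on sets of positive measure. So $g$ is monotone on no interval, and therefore has a local maximum. This contradicts $(*)$ with $\psi=x_2$.
\end{enumerate}
If $F$ is nonempty, there is thus an arc in a coordinate patch which meets $F$ and whose endpoints are outside $F$. The maximum of $x_2$ on the part of $F$ in this arc contradicts $(*)$. Hence $F$ is empty.\hfill$\square$

\section{Proof of Theorem \ref{quasi}}

Until the end of the proof we work in $\R^3$, with cylindrical coordinates $(\rho,\theta,x_3)$. The positive constants
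$$\eta,\quad\epsilon,\quad L^{-1},\quad\alpha,\quad\delta$$
are chosen in this order, each small enough in terms of the preceding ones. Only $\alpha$ and $\delta$ depend on $\kappa$. We then choose two large exponents, first $A$ and then $I$. Finally the integer $m$ tends to infinity. The constants $c,C$ do not depend on $m$ or on the index $j$ below. The constants in $O(\eta)$ are absolute.

\subsection{The notch and the weights}

Put $R=1+m^{-1/9}$ and
$$b_j=(1+L\alpha)^jm^{-1/4},\qquad\ell_j=\alpha b_j,\qquad\tau_j=(1+\eta)^jm^{3/4}.$$
Let $J$ be the largest index with $b_J\le m^{-1/8}$. Then $J=O(\log m)$. For $0\le j\le J$ we have $\tau_j\le m^C$ and $\tau_j\ell_j\ge\alpha m^{1/2}$. Also
\begin{equation}\label{gain}
\tau_J\ell_J\ge c\,m^{\beta/8},\qquad\beta=\frac{\log(1+\eta)}{\log(1+L\alpha)}.
\end{equation}
We take $\alpha$ so small that $\beta>8(\kappa+1)$.

Define orthonormal coordinates $(r,q)$ in the meridian half-plane by
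$$d:=R-\rho=(r-q-b_0)/\sqrt2,\qquad x_3=(r+q-b_0)/\sqrt2.$$
The unperturbed notch is $\{|q|<\alpha r,\ d>0\}$. It has two \emph{walls} $\Sigma_\pm=\{q=\pm\alpha r\}$ and a \emph{cap} $\{d=0\}$. The cap meets $\Sigma_\pm$ at $r=b_0/(1\mp\alpha)$. To the wall $\Sigma_\varsigma$ we attach the orthogonal coordinates
$$s=\frac{r+\varsigma\alpha q}{1+\alpha^2},\qquad y=\frac{\alpha r-\varsigma q}{1+\alpha^2}.$$
On the wall, $y=0$ and $s=r$. Inside the notch, $y>0$. The vector field
$$\mathbf e=(1+\alpha^2)\partial_r+\epsilon\,\partial_\theta$$
does not depend on $m$. It satisfies $\mathbf es=1$, $\mathbf ey=\alpha$ and $\mathbf ed>\frac12$.

Put $K_j(a)=[b_{j-1}-a\ell_{j-1},\,b_j+a\ell_j]$. Let $\chi_j^a$ be a cut-off equal to $1$ on $K_j(a)$, supported in $K_j(a+0.1)$, and with $k$-th derivative $O(\ell_j^{-k})$. Put $\varsigma_j=(-1)^j$. We call $\Sigma_{\varsigma_j}$ the \emph{wall of stage $j$}.

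For $0\le j\le J$, $r\in K_j(1)$ and $|q|\le2\ell_j$, define
$$V_j=v_j(r)+\epsilon\tau_j\Big(\varsigma_jq+\frac{q^2}{200\,\ell_j}\Big),\qquad v_j'(r)=-\tau_j\Big(1+2\eta\,\frac{r-b_{j-1}}{b_j-b_{j-1}}\Big),$$
with $v_0(b_0)=-m^{1/2}$ and $v_{j+1}(b_j)=v_j(b_j)$. Since $\alpha\ll\epsilon\ll\eta$, we have
\begin{equation}\label{slopes}
\begin{array}{ll}
\partial_sV_j=-\tau_j(1+O(\eta))&\text{in the coordinates of either wall},\\
\partial_yV_j\ge-1.05\,\epsilon\tau_j&\text{in those of the wall of stage }j,\\
\partial_yV_j\ge0.95\,\epsilon\tau_j&\text{in those of the opposite wall}.
\end{array}
\end{equation}

Let $V$ be the maximum of the $V_j$ that are defined at a given point. For $|r-b_j|\le\ell_j$ we have $v_{j+1}'-v_j'\ge\eta\tau_j/2$, whereas $|V_j-v_j|\le3\epsilon\tau_j\ell_j$. So $V_{j+1}-V_j$ increases along both walls, and changes sign within $|r-b_j|<\ell_j/10$. Hence $V$ is Lipschitz, and in the notch
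\begin{equation}\label{margin}
V-V_j\ge c\,m^{1/2}\qquad\text{if }r\in K_j(1)\setminus K_j(0.1)\text{ and }r\le b_J.
\end{equation}
From the definition and (\ref{gain}), we also have
\begin{equation}\label{size}
V\le-\tfrac12m^{1/2},\qquad V\ge-2m^{1/2}\ \text{ for }r\le b_0+2\ell_0,\qquad V\le-m^{\kappa+1}\ \text{ for }r\ge b_J.
\end{equation}

\subsection{The approximate solution}

The first lemma, proved in Appendix A, fixes the frequency $\mu$ and gives the trapped mode. Put $h_0=1/m$.

\begin{lemm}\label{core}
There are $\mu=m(1+o(1))$ and a real function $u_0\in H^1_0$ of the unperturbed notch, supported in $\{d\le\ell_0/4\}$, with the following properties.
\begin{itemize}
\item[(a)] $Pu_0=0$ for $d<\ell_0/8$, $\norm{Pu_0}\le e^{-cm^{5/8}}$, and $\norm{u_0}_{\{d>h_0\}}\ge m^{-C}$.
\item[(b)] Let $x$ be a point of the cap at distance at least $h_0$ from its edges, with $\cos m\theta\ge\frac12$. Then $u_0$ extends to a solution of $Pu_0=0$ in $B(x,ch_0)$. In this ball, for some $a(x)\ge e^{-Cm^{5/12}}$,
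$$h_0\partial_du_0\ge a(x),\qquad|u_0|+h_0|\nabla u_0|+h_0^2|\nabla^2u_0|\le Ca(x).$$
\end{itemize}
\end{lemm}

For $1\le j\le J$, we use the coordinates $(s,y)$ of the wall of stage $j$ and put
$$\frac1{h_j}=\Big\lfloor\frac2{13}\sqrt{\mu^2+\tau_j^2}\Big\rfloor,\qquad\Theta=\frac{\theta-\epsilon s}{h_j},\qquad Y=\frac y{h_j},\qquad S=\frac{s-b_j}{\ell_j}.$$
The angle $\Theta$ is well defined modulo $2\pi$, and $\mathbf e\Theta=0$. Moreover
\begin{equation}\label{scales}
h_j/\ell_j\le Cm^{-3/4},\qquad cm^{-1/4}\le h_j\tau_j\le7,\qquad h_j\mu\le7.
\end{equation}
Fix a smooth $\chi_*$ equal to $1$ on $(-\infty,1/200]$ and to $0$ on $[1/100,\infty)$. The second lemma is proved in Appendix B.

\begin{lemm}\label{wave}
Let $I$ be given and $m$ be large. For $1\le j\le J$ there are a smooth real function $U_j(\Theta,Y,S)$ and a Lipschitz function $H_j(\Theta,S)$, both $2\pi$-periodic in $\Theta$, with the following properties.
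\begin{itemize}
\item[(a)] $U_j=0$ on $\{Y=H_j\}$, $-1\le H_j\le3$, $-1.8\le\partial_\Theta H_j\le0.65$, and $|\partial_SH_j|\le C$.
\item[(b)] For $\Theta$ in a fixed interval $\mathcal I$, the function $H_j$ is smooth and $|\partial_YU_j|\ge c$ where $|Y-H_j|\le c$. There the derivatives of $H_j$ and $U_j$ of each order are bounded.
\item[(c)] For $Y\ge-2$, the function
$$u_j=\chi_j^{0.3}(s)\,\chi_*(y/\ell_j)\,\exp(V_j|_{y=0})\,U_j$$
satisfies $|u_j|+|\nabla u_j|+|Pu_j|\le m^Ce^V$. If also $r\le b_J$, then $|Pu_j|\le m^{-I}e^V$.
\end{itemize}
The constants in (a) and (b) do not depend on $I$.
\end{lemm}

We now cut grooves in the walls. Let $N_0$ be the set where the three functions
$$\g_0=d,\qquad\g_\varsigma=y-\sum_{j\ge1,\ \varsigma_j=\varsigma}h_j\chi_j^{0.4}(s)H_j(\Theta,S)\quad(\varsigma=\pm)$$
are positive. The terms of each sum have disjoint supports. Since $\mathbf e\Theta=0$ and $h_j/\ell_j\to0$, these functions satisfy
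\begin{equation}\label{lip}
|\nabla\g|\le5,\qquad\mathbf e\g\ge\alpha-o(1)\qquad\text{almost everywhere in }\{\tfrac12<\rho<2\}.
\end{equation}
On $\Sigma_-$ the support of $u_0$ ends before $r=b_0-0.6\ell_0$, and the grooves start at $r=b_0-0.5\ell_0$. On $\Sigma_+$ the grooves start near $b_1$. So the grooves do not meet the support of $u_0$. The functions $u_0,\dots,u_J$ have disjoint supports, and their sum $\bar u$ vanishes on $\partial N_0$.

Next we enlarge $N_0$ by small ridges, in which the controls will be placed. For $j\ge1$, let $\mathcal J_j$ be the set of $s\in K_j(1)$ such that $s\le b_J-h_J$ and
$$V-V_j\le A\log m\qquad\text{at the point }(s,0)\text{ of the wall of stage }j.$$
It is an interval, contained in $K_j(0.1)$. We replace $H_j$ by
$$H_j'=H_j-\delta\,\omega(\Theta)\,\omega_j(s).$$
Here $\omega\in C_0^\infty(\mathcal I)$ is fixed and equals $1$ on a subinterval. The function $\omega_j\in C_0^\infty(\mathcal J_j)$ equals $1$ at distance at least $h_j$ from the ends of $\mathcal J_j$, and its $k$-th derivative is $O(h_j^{-k})$. Both take values in $[0,1]$.

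In the same way, we replace the cap by $d/h_0=-\delta\,\omega_*(m\theta)\,\omega_0(x_3)$. The periodic bump $\omega_*$ is supported where the cosine exceeds $\frac12$. The cut-off $\omega_0$ vanishes within $h_0$ of the edges of the cap, and equals $1$ beyond $2h_0$.

Let $G$ be the part of the enlarged notch where $r<b_J+\ell_J$. By Lemmas \ref{core} and \ref{wave}, $\bar u$ is defined on $G$. The control set $\Oo\subset G$ consists of
\begin{itemize}
\item the sets $\{H_j-\delta<Y<H_j-\delta/2,\ \omega\,\omega_j=1\}$, for $1\le j\le J$;
\item the set $\{-\delta<d/h_0<-\delta/2,\ \omega_*\omega_0=1\}$;
\item the far end $G\cap\{r>b_J\}$.
\end{itemize}

\subsection{Estimate in the enlarged notch}

\begin{prop}\label{glob}
If $A$ is large enough, there is $C$, independent of $I$, such that for large $m$
$$\norm{e^V\phi}\le m^C\big(\norm{e^VP\phi}+\norm{e^V\phi}_{\Oo}\big),\qquad\phi\in D(G).$$
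\end{prop}

\begin{proof}
Let $Z_j$ be the set of points of $G$ with $r\in K_j(0.2)$ at which either $d\le2h_0$, or $j\ge1$ and $Y\le5$. Choose a cut-off $\xi_j$ equal to $1$ outside these two layers, and equal to $0$ where $d\le h_0$ and where $Y\le4$. Its first two derivatives are $O(m^C)$. Put $\phi_j=\chi_j^{0.1}(r)\,\xi_j\,\phi$. The support of $\phi_j$ meets $\partial G$ only on the wall opposite to that of stage $j$. For $j=0$, this is because $\Sigma_+$ begins after $r=b_0+\ell_0$.

\medskip\noindent{\it Step 1: estimate away from the layers.}
Let $\g$ be the defining function of the opposite wall, with its grooves and ridges. In the coordinates $(\theta,s,y)$ of that wall, $\partial_y\g=1$, and Lemma \ref{wave}(a) gives $\partial_s\g\le0.65\,\epsilon+O(\delta)+o(1)$. Since $V_j$ does not depend on $\theta$, we obtain from (\ref{slopes})
$$(1+\alpha^2)\nabla V_j\cdot\nabla\g=\partial_yV_j+\partial_sV_j\,\partial_s\g\ge(0.95-0.7)\,\epsilon\tau_j>0.$$
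So $V_j$ is admissible near the support of $\phi_j$.

In the frame associated with $(r,q,\theta)$, the Hessian of $V_j$ is diagonal, with entries
$$-\frac{2\eta\tau_j}{L\ell_{j-1}},\qquad\frac{\epsilon\tau_j}{100\,\ell_j},\qquad\frac{\partial_qV_j-\partial_rV_j}{\sqrt2\,\rho}>0.$$
We have $|\partial_rV_j|\approx\tau_j$ and $|\partial_qV_j|\approx\epsilon\tau_j$. In particular, every vector $\xi$ satisfies $|\xi_r|\le2|\nabla V_j\cdot\xi|/\tau_j+2\epsilon|\xi_q|$. As $L\gg\epsilon^{-3}$, it follows that
$$V_j''(\nabla V_j,\nabla V_j)\ge c\,\frac{\tau_j^3}{\ell_j},\qquad V_j''(\xi,\xi)\ge-\frac{C}{\tau_j\ell_j}(\nabla V_j\cdot\xi)^2.$$
Also $|\Delta V_j|+|\Delta^2V_j|\le C\tau_j/\ell_j$. In Lemma \ref{carl}, use
$$\norm{\mathcal Tw}^2\ge2\norm{\nabla V_j\cdot\nabla w}^2-\norm{w\,\Delta V_j}^2.$$
Since $\tau_j\ell_j\to\infty$, all the negative terms are absorbed, and
\begin{equation}\label{stage}
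\norm{e^{V_j}\phi_j}\le\norm{e^{V_j}P\phi_j}.
\end{equation}

\noindent{\it Step 2: estimate in the layers.}
Let $x\in Z_j$. Put $h=h_0$ if $x$ is in the layer of the cap, and $h=h_j$ otherwise. Suppose that $\Oo$ contains a ball of radius $ch$ within distance $Ch$ of $x$. We claim that, with $B^*=B(x,C'h)$,
\begin{equation}\label{cell}
\norm{|\phi|+h|\nabla\phi|}_{B(x,h)}\le m^{-A}\norm\phi_{B^*}+m^{C_A}\big(\norm{P\phi}_{B^*}+\norm\phi_{\Oo\cap B^*}\big).
\end{equation}
To see this, dilate by $1/h$. The frequency becomes at most $7$, and our coordinates become nearly Euclidean on bounded sets.

Near a wall, $G$ lies above a graph of bounded slope whose height is between $-2$ and $3$. Let $x_0$ be the point above $x$ at height $Y_0$. A boundary point in $B(x_0,Y_0+6)$ is at horizontal distance $O(Y_0^{1/2})$ from $x_0$, and at vertical distance at least $Y_0-3$. So, for a large absolute constant $Y_0$, the set $G\cap B(x_0,Y_0+6)$ is star-shaped about $x_0$. Moreover $B(x,2)\subset B(x_0,Y_0+5)$.

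Near the cap, $G$ is a half-space or a convex dihedral angle, perturbed by a graph of height and slope $O(\delta)$. It is star-shaped, in a fixed ball containing $B(x,3)$, about a nearby point $x_0$ at distance at least $1$ from the faces.

In both cases, $B(x_0,\frac12)$ is joined to the ball in $\Oo$ by a bounded number of interior balls. Corollary \ref{three} with $\lambda=A\log m+C$, followed by (\ref{cacc}), proves (\ref{cell}). The constants do not depend on $I$.

The assumption on $x$ holds in the layer of the cap, for $s\in\mathcal J_j$, and for $s\ge b_J-h_J$. At every other point of $Z_j$ we have $e^{V_j}\le Cm^{-A}e^V$. The weights vary by a bounded factor on $B^*$, by (\ref{scales}). Put
$$X=\norm{e^V\phi},\qquad X'=\norm{e^VP\phi}+\norm{e^V\phi}_{\Oo}.$$
By (\ref{cacc}), $\norm{e^V\nabla\phi}\le m^C(X+X')$. Multiply (\ref{cell}) by the weight, and sum the squares over a covering with bounded overlap. We get
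\begin{equation}\label{layer}
\norm{e^{V_j}(|\phi|+|\nabla\phi|)}_{Z_j}\le m^{C_1-A}X+m^{C}X',
\end{equation}
where $C_1$ does not depend on $A$.

\medskip\noindent{\it Step 3: summation.}
In (\ref{stage}), the terms of $P\phi_j$ containing a derivative of $\xi_j$ are bounded by $m^C$ times (\ref{layer}). Those containing a derivative of $\chi_j^{0.1}$ are bounded by $e^{-cm^{1/2}}(X+X')$, by (\ref{margin}). The only exception is the right end of $\chi_J^{0.1}$. It lies in the far end of $G$, and contributes at most $m^CX'$, by (\ref{cacc}).

At every point of $G\setminus\Oo$ there is $j$ with $V=V_j$ and $\chi_j^{0.1}=1$. Summing (\ref{stage}) and (\ref{layer}) over the $O(\log m)$ stages, we find
$$X\le m^{C_2-A}X+m^CX',$$
with $C_2$ independent of $A$. We fix $A=C_2+1$.
\end{proof}

\subsection{Correction of the solution and of the boundary}

Put $f=-1_{\{r<b_J\}}P\bar u$. Lemma \ref{core}(a), Lemma \ref{wave}(c) and (\ref{size}) give $\norm{e^{-V}f}\le Cm^{-I}$. By Proposition \ref{glob}, the linear form
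$$(e^VP\phi,\ e^V\phi|_{\Oo})\longmapsto(f,\phi),\qquad\phi\in D(G),$$
has norm at most $m^{C-I}$. The Riesz theorem gives real functions $\tilde u$ and $g$, with $g$ supported in $\Oo$, such that $(\tilde u,P\phi)=(f+g,\phi)$ for all $\phi\in D(G)$. The Dirichlet Laplacian is self-adjoint, so
\begin{equation}\label{corr}
\tilde u\in D(G),\qquad P\tilde u=f+g,\qquad\norm{e^{-V}\tilde u}+\norm{e^{-V}g}\le m^{C-I}.
\end{equation}
Thus $u=\bar u+\tilde u$ satisfies $Pu=0$ in $G\setminus\overline{\Oo}$. It vanishes on the walls and on the cap, except along the ridges. There we replace the boundary by the zero set of $u$.

Consider a ridge of stage $j\ge1$. After dilation by $1/h_j$, the boundary of $G$ is uniformly smooth near the ridge. Away from $\Oo$ we have $P\tilde u=f=O(m^{-I}e^V)$. Hence (\ref{corr}) and the local $W^{2,p}$ estimates, with $p>3$, give
\begin{equation}\label{C1}
|\tilde u|+h_j|\nabla\tilde u|\le m^{C-I}e^V\le Cm^{C+A-I}e^{V_j}
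\end{equation}
on the segments
$$\max(H_j',H_j-\delta/4)\le Y\le H_j+\delta/4,\qquad\Theta\in\supp\omega,\quad s\in\mathcal J_j.$$
The exponent $C$ does not depend on $I$. We now fix $I$ so large that the right side of (\ref{C1}) is $o(1)e^{V_j}$.

Suppose for instance that $\partial_YU_j>0$ on these segments. By Lemma \ref{wave}(b), $u$ is strictly increasing on each segment and positive at its top. At the bottom, $u$ is zero if $H_j'=H_j$. If $H_j'<H_j$, then $u$ is negative at the bottom: either $\tilde u=0$ and $u_j<0$ there, or $u_j\le-c\delta e^{V_j}$.

So $u$ has exactly one zero $Y=\tilde H_j$ on each segment. The function $\tilde H_j$ is continuous, and equals $H_j$ where $H_j'=H_j$. On the open set where $H_j'<H_j$, the implicit function theorem and (\ref{C1}) show that $h_j(\tilde H_j-H_j)$ has gradient $o(1)$ in the original variables. It is therefore Lipschitz with constant $o(1)$.

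The same argument applies to the cap. We use Lemma \ref{core}(b), and the fact that $m^Ce^V=o(a(x))$, by (\ref{size}).

Let $N$ be the notch $N_0$ with these corrected boundaries. Its three defining functions still satisfy (\ref{lip}), with $5$ replaced by $6$. The set $N\cap\{r<b_J+\ell_J\}$ is contained in $G$, and it meets $\Oo$ only where $r>b_J$. The function $u$ vanishes on the corresponding part of $\partial N$.

Let $\chi(r)$ be a cut-off equal to $1$ for $r\le b_J+\ell_J/4$ and to $0$ for $r\ge b_J+\ell_J/2$. Then $\phi=\chi u$ belongs to $H^1_0(N)$, and $P\phi$ is supported in $\{r\ge b_J\}$. From (\ref{corr}), (\ref{cacc}), (\ref{size}) and Lemmas \ref{core} and \ref{wave}, we obtain
\begin{equation}\label{final}
\norm{P\phi}\le m^Ce^{-m^{\kappa+1}},\qquad\norm\phi\ge m^{-C}.
\end{equation}
On the support of $\phi$ we have $d\le2m^{-1/8}$, and hence $\rho>1$.

\subsection{End of the proof}

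Choose $m_k\to\infty$ very fast. Let $N_k$ be the notch built with $m=m_k$, restricted to $\rho>3/4$ and translated by $2^{-k-2}$ along the $x_3$ axis. The part of $N_k$ in $\{\rho\ge1\}$ lies in $|x_3-2^{-k-2}|\le2m_k^{-1/9}$. So these parts have disjoint closures, and they accumulate only at the circle $\{\rho=1,\ x_3=0\}$. Put
$$\Omega=\{\rho<1,\ |x_3|<1\}\cup\bigcup_{k\ge1}N_k.$$
This is a bounded connected open set. Near its lateral boundary it is given by $\g>0$, where
$$\g=\max\Big(1-\rho,\ \sup_k\min(\g_0^k,\g_+^k,\g_-^k)\Big)$$
and the $\g^k$ are the defining functions of $N_k$.

The field $\mathbf e$ is the same for all the notches. By (\ref{lip}), $\g$ is Lipschitz and increases along $\mathbf e$ at a rate at least $\alpha/2$. Near a boundary point $x$, it therefore increases at a rate at least $\alpha/4$ along the constant vector $\mathbf e(x)$. So $\Omega$ lies locally above a Lipschitz graph. The same is clear near the top and the bottom of the cylinder.

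The function $\phi$ of the $k$-th notch, normalized and extended by zero, belongs to $D(\Omega)$. Since $\mu_k=m_k(1+o(1))$, (\ref{final}) proves Theorem \ref{quasi} for $n=3$.

For $n>3$, take $\Omega\times(0,\pi)^{n-3}$ and multiply $\phi_k$ by $\sin x_4\cdots\sin x_n$. This replaces $\mu_k^2$ by $\mu_k^2+n-3$, and (\ref{final}) again gives the result.\hfill$\square$

\section*{Appendix A: Proof of Lemma \ref{core}}

Let $\mathcal D$ be the meridian section $\{|q|<\alpha r,\ d>0,\ r<2b_0\}$, a convex quadrilateral. Let $\mu^2$ be the first Dirichlet eigenvalue of
$$-\partial_\rho^2-\rho^{-1}\partial_\rho-\partial_{x_3}^2+m^2\rho^{-2}$$
on $L^2(\mathcal D,\rho\,d\rho\,dx_3)$. Let $W>0$ be its eigenfunction, with $\max W=1$. A test function in a square of side $m^{-2/3}$ adjacent to the middle of the cap gives $0\le\mu^2-m^2/R^2\le Cm^{4/3}$. So $Q=m^2\rho^{-2}-\mu^2$ satisfies
$$cm^2d-Cm^{4/3}\le Q\le Cm^2d.$$

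For $d\ge\ell_0/16$ we have $Q\ge cm^2\ell_0$. There the maximum principle bounds $W$ by $\exp(-cm\ell_0^{1/2}(d-\ell_0/16))$. Hence $W\le e^{-cm^{5/8}}$ for $d\ge\ell_0/10$. Put $u_0=\chi(d)W\cos m\theta$, where $\chi=1$ for $d\le\ell_0/8$ and $\chi=0$ for $d\ge\ell_0/4$. Caccioppoli's inequality gives the bound on $Pu_0$.

At a maximum point of $W$ we have $Q\le0$, so $d\le Cm^{-2/3}$. In a strip of this width, the equation dilated by $m^{2/3}$ has bounded coefficients. By the H\"older estimate up to the boundary, $W\ge\frac12$ on a disc of radius $cm^{-2/3}$ which lies at distance at least $cm^{-2/3}$ from $\partial\mathcal D$. This completes (a).

Let $x$ be as in (b), and let $x^*$ be the point at distance $h_0/4$ from $x$ along the inner normal. The cap has length $O(m^{-1/4})$. We can join $x^*$ to the disc above by a Harnack chain of $O(m^{5/12})$ discs of radius $cm^{-2/3}$ and $O(\log m)$ smaller ones. Thus $W(x^*)\ge e^{-Cm^{5/12}}$.

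Now dilate by $1/h_0$. The half-disc of radius $\frac12$ about $x$ lies in $\mathcal D$, and the coefficients are uniformly analytic there. By the boundary Harnack inequality and Hopf's lemma, the normal derivative of $W$ at $x$ and the supremum of $W$ on a smaller half-disc are both comparable to $W(x^*)$. By analytic regularity up to a flat Dirichlet boundary \cite{MN}, $W$ extends to a solution in a disc of fixed radius about $x$, with $C^2$ norm $O(W(x^*))$. Shrinking this disc gives (b), with $a(x)=cW(x^*)$.\hfill$\square$

\section*{Appendix B: Proof of Lemma \ref{wave}}

\noindent{\bf 1. The model staircase.}
Put $\sigma_5=\sqrt{69}/2$ and $\sigma_6=5/2$. Put $\Lambda_k^*=i\sigma_k$ for $k=5,6$, and $\Lambda_k^*=-\sqrt{k^2-169/4}$ for $k\ge7$. Then $(\Lambda_k^*)^2=k^2-(13/2)^2$ for all $k\ge5$. Consider
\begin{align*}
U^*&=\cos(5\Theta+\sigma_5Y)-\cos(6\Theta+\sigma_6Y)\\
&=2\sin\frac{11\Theta+(\sigma_5+\sigma_6)Y}2\,\sin\frac{\Theta-(\sigma_5-\sigma_6)Y}2.
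\end{align*}
Its zero set contains the graph of a $2\pi$-periodic sawtooth function $H^*$. This graph rises from $(0,0)$ with slope $1/(\sigma_5-\sigma_6)=0.604\ldots$, up to the height $2.78\ldots$. It then falls to $(2\pi,0)$ with slope $-11/(\sigma_5+\sigma_6)=-1.653\ldots$.

In each period the graph contains exactly twelve critical points $(\Theta_l,Y_l)$ of $U^*$. They all lie on the rising segment, whose two ends are among them, so their heights $Y_l$ are distinct. At each of them two nodal lines cross, and the Hessian is nondegenerate. We take for $\mathcal I$ the middle third of the falling part.

\medskip\noindent{\bf 2. Keeping the crossings.}
For a real function $U(\Theta,Y)$, let $\mathcal BU\in\R^{36}$ be the list of the values of $U$, $\partial_\Theta U$ and $\partial_YU$ at the twelve points. We claim that, for some integer $k_*$, the real-linear map
\begin{equation}\tag{B.1}\label{onto}
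(c_k)_{5\le k\le k_*}\longmapsto\mathcal B\Big(\re\sum_kc_ke^{ik\Theta+\Lambda_k^*Y}\Big),\qquad c_k\in\mathbb C,
\end{equation}
is onto. Otherwise there are real numbers $a_l,a_l',a_l''$, not all zero, such that
$$\sum_l(a_l+ika_l'+\Lambda_k^*a_l'')\,e^{ik\Theta_l+\Lambda_k^*Y_l}=0\qquad\text{for all }k\ge7.$$
Among the indices $l$ with a nonzero triple, take the one for which $Y_l$ is smallest. Its coefficient stays away from zero as $k\to\infty$, and the other terms are exponentially smaller. This is a contradiction.

The integer $k_*$ is absolute, and is fixed before $\eta$. Note that $\mathcal BU^*=0$.

\medskip\noindent{\bf 3. The exponents.}
Fix $j$ and omit it from the notation. Put $\psi(s)=V_j|_{y=0}$, $\nu=h/\ell$ and
$$t(S)=-h\psi'(s)=h\tau(1+O(\eta)).$$
We have $\rho=\rho_0(S)+c_1\nu\ell Y$, where $\rho_0=1+o(1)$. Here $c_1=\partial_y\rho$ and $c_2=\partial_s\rho$ are constants. For any function $g(S,Y)$,
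$$(1+\alpha^2)h^2P\big(e^{\psi+ik\Theta}g\big)=e^{\psi+ik\Theta}\mathcal L_kg,$$
where, with $\mathcal M_k=\nu\partial_S-t-ik\epsilon$,
$$\mathcal L_k=\partial_Y^2+\mathcal M_k^2+(1+\alpha^2)(h^2\mu^2-k^2\rho^{-2})+\nu\ell\rho^{-1}(c_1\partial_Y+c_2\mathcal M_k).$$
The part of order zero in $\nu$ is $\partial_Y^2-\Lambda_k(S)^2$, with
$$\Lambda_k^2=(1+\alpha^2)(k^2\rho_0^{-2}-h^2\mu^2)-(t+ik\epsilon)^2.$$
The choice of $h$ gives $h^2\mu^2+t^2=(13/2)^2+O(\eta)$. So, for $5\le k\le k_*$, we can choose the root $\Lambda_k=\Lambda_k^*+O(\eta)$. Its derivatives in $S$ are bounded uniformly in $m$ and $j$.

Since $\im\Lambda_k^2=-2k\epsilon t$, we have $\re\Lambda_k=-k\epsilon t/\im\Lambda_k$ for $k=5,6$. Now $5/\sigma_5=1.203\ldots$ and $6/\sigma_6=2.4$. For $k\ge7$ we have $\re\Lambda_k\le-2$. In all cases $\re\Lambda_k\le-1.15\,\epsilon h\tau$. Comparing with (\ref{slopes}) and (\ref{scales}), we obtain the key inequality
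\begin{equation}\tag{B.2}\label{key}
e^{\psi+\re\Lambda_kY}\le Ce^{V_j-0.1\,\epsilon\tau y}\le Ce^{V_j-cm^{-1/4}|Y|},\qquad-2h\le y\le\ell/100.
\end{equation}

\medskip\noindent{\bf 4. The expansion.}
We seek $U_j=\sum_{p=0}^{I'}\nu^pU^{(p)}$, with
$$U^{(p)}=\re\sum_{k=5}^{k_*}e^{ik\Theta+\Lambda_k(S)Y}a_{k,p}(S,Y),$$
where $a_{k,p}$ is a polynomial in $Y$ of degree at most $2p$. Expand $e^{-\Lambda_kY}\mathcal L_ke^{\Lambda_kY}$ in powers of $\nu$. The coefficient of $\nu^l$ raises the degree in $Y$ by at most $l$. So the equation of order $p$ is
$$(\partial_Y^2+2\Lambda_k\partial_Y)a_{k,p}=\text{a known polynomial of degree at most }2p-1,$$
with right side zero for $p=0$. Since $\Lambda_k$ stays away from zero, this has a solution of degree at most $2p$, and the value $a_{k,p}(S,0)$ is free.

For small $\eta$, the map (\ref{onto}) remains onto when $\Lambda_k^*$ is replaced by $\Lambda_k(S)$. It then has a bounded right inverse that is smooth in $S$. We use it to choose the free values so that $\mathcal BU^{(p)}=0$ for all $p$ and $S$. For $p=0$, we take them within $O(\eta)$ of the coefficients of $U^*$. All the coefficients of the polynomials then have uniformly bounded derivatives in $S$.

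The remainder in $\mathcal L_k$ is bounded by $e^{\re\Lambda_kY}$ times a finite sum of terms $C(\nu(1+Y^2))^p$ with $p>I'$. By (\ref{key}) and $\nu\le Cm^{-3/4}$, each such term contributes $O(m^{-p/4})e^{V_j}$. Since $h^{-2}\le m^C$, we can choose $I'$ so that
$$|P(e^\psi U_j)|\le m^{-I-1}e^{V_j}.$$
The derivatives of $\chi_*$ contribute $O(e^{-cm^{1/2}})e^{V_j}$, by (\ref{key}). For $r\le b_J$, those of $\chi_j^{0.3}$ contribute $O(e^{-cm^{1/2}})e^V$, by (\ref{margin}). The other bounds in (c) follow from (\ref{key}).

\medskip\noindent{\bf 5. The zero set.}
On the strip $|Y|\le5$, the function $U_j$ is within $O(\eta)+o(1)$ of $U^*$ in the $C^4$ norm in $(\Theta,Y)$. Its derivatives in all three variables are bounded, and $\mathcal BU_j=0$ exactly. Away from the twelve points, the implicit function theorem gives a zero curve of $U_j$ that is $C^1$-close to the graph of $H^*$.

Near one of these points, take affine coordinates $(X_1,X_2)$ along the two nodal lines of $U^*$. Since $U_j$ vanishes there to second order, the quotient $U_j(X_1,\zeta X_1,S)/X_1^2$ is smooth in $(X_1,\zeta,S)$. In $(X_1,\zeta)$ it is $C^1$-close to the corresponding quotient for $U^*$, which has a simple zero at $\zeta=0$. We obtain a smooth zero curve $X_2=X_1\zeta(X_1,S)$ through the point, $C^1$-close to the $X_1$ axis. The same holds for the other axis.

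These arcs fit together into a graph $Y=H_j(\Theta,S)$ through the twelve points. It is smooth between them, and its slope is within $O(\eta)+o(1)$ of that of $H^*$. This proves (a) and (b). The terms with $p\ge1$ are $o(1)$, so the constants do not depend on $I$.\hfill$\square$

\end{document}
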